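\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rich}{\mathcal{R}^{\circ}}
\newcommand{\Dsg}{\mathcal{D}_{\mathrm{sg}}}
\newcommand{\Dfd}{\mathcal{D}_{\mathrm{fd}}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\op}{\mathrm{op}}
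\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\nil}{nil}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Gr}{Gr}

\title{Transverse Links and Braid Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a braid variety is determined, up to torus factors, by the transverse isotopy class of its link, and that an open positroid variety is determined, up to torus factors, by the smooth isotopy class of its link. In particular, the positroid Catalan variety of a positroid knot is an invariant of the knot. The proof associates singularity categories to quasipositive braids and carries them through arbitrary sequences of conjugations and positive Markov moves. It applies to open Richardson varieties in every symmetric Kac--Moody type.
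\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article asks how much of a braid variety is remembered by its link. An open positroid variety, and more generally a braid variety, comes with a link in $S^3$ that can be regarded as Legendrian, as transverse, or as smooth. The Legendrian link is known to determine the variety up to torus factors, and the smooth link is known to determine its equivariant cohomology groups. We show that the transverse link already determines the variety. For open positroid varieties, we show that the smooth link does.

The difficulty is that a transverse isotopy between two braids is a sequence of Markov moves whose intermediate braids have uncontrolled negative crossings, and no braid variety is attached to such braids. We therefore carry a different object along the isotopy. It is a dg-algebra with finite-dimensional cohomology, which plays the role of an effective divisor in a preprojective algebra. Its singularity category does not change along the way, and at both ends the variety can be rebuilt from that category.

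\subsection{Scientific Context}

Galashin and Lam \cite{GL2} associated a link to each open positroid variety \cite{KLS,Pos}, and to each open Richardson variety of type $A$. They identified the equivariant cohomology of the variety with a part of the Khovanov--Rozansky homology of the link. Casals, Gorsky, Gorsky and Simental \cite{CGGS} proved that four braids attached to one positroid give Legendrian isotopic links, up to unlinked unknots. Using the invariance of the Legendrian contact dg-algebra, they deduced that the four braid varieties agree up to tori. Further smooth isotopies between presentations of one positroid link are constructed in \cite{GL3}. These results do not compare the varieties of two different positroids whose links happen to be smoothly isotopic.

A similar gap appears for positive braids. Fomin, Pylyavskyy, Shustin and Thurston \cite[Section 11]{FPST} showed that Markov moves \emph{through positive braids} preserve the mutation class of the associated quiver. Etnyre and Van Horn-Morris \cite{EV} showed that positive braids with isotopic closures are related by positive Markov moves, but their result does not keep the intermediate braids positive.

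Our algebraic tools are the tilting ideals of \cite{IR,BIRS}, the functions $\varphi_M$ of Lusztig and Geiss--Leclerc--Schr\"oer \cite{Lus,GLS1,GLS2,GLS3}, and Leclerc's category of an open Richardson variety \cite{Lec}. In Dynkin type, Kalck \cite{Kal} identified Leclerc's stable category with a singularity category. See \cite{Bi,CC} for other categorical approaches to Richardson and braid varieties. Our divisors are modeled on Seidel's noncommutative divisors \cite{Sei}. Their behavior under Markov moves is an algebraic counterpart of Orevkov's theorem that destabilization preserves quasipositivity \cite{Or}, which was recently refined to Hurwitz orbits in \cite{LLS}.

\subsection{Main Results}

We write $X\approx X'$, and say that two varieties are \emph{isomorphic up to tori}, if $X\times(\C^*)^a\cong X'\times(\C^*)^{a'}$ for some $a,a'\geq0$.

Let $\beta=\s_{i_1}\cdots\s_{i_\ell}$ be a positive braid word on $n$ strands with Demazure product $w_0$. The braid variety $X(\beta)$ consists of the sequences $(F_0,\dots,F_\ell)$ of complete flags in $\C^n$ that start at the standard flag and end at the antistandard flag, and in which $F_{j-1}$ and $F_j$ differ exactly in dimension $i_j$. Reading such a sequence backwards shows that $\beta$ and its reverse give isomorphic varieties, so this agrees with the matrix definition by \cite[Theorem 1.4]{CGGS}. Let $L(\beta)$ be the closure of $\Delta^{-1}\beta$, where $\Delta$ is the half twist. Like any closed braid, it is a transverse link in the standard contact $S^3$.

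The first result is proved in Section \ref{sec:braid}.

\begin{thm}\label{thm:transverse}
Let $\beta,\beta'$ be positive braid words with Demazure product $w_0$, on any numbers of strands. Suppose that $L(\beta)$ and $L(\beta')$ are transversely isotopic, possibly after adding split unknots of self-linking number $-1$. Then $X(\beta)\approx X(\beta')$.
\end{thm}

Write $\s_w$ for the positive lift of a permutation $w$. A \emph{positroid pair} is a pair $u\leq w$ in $S_n$ with $w$ a $k$-Grassmannian permutation. It indexes an open positroid variety $\Pi_{u,w}\subseteq\Gr(k,n)$, and its \emph{positroid link} $L(u,w)$ is the closure of $\s_u^{-1}\s_w$. The second result, proved in Section \ref{sec:positroid}, has no contact geometry in its hypotheses.

\begin{thm}\label{thm:smooth}
Let $(u,w)$ and $(u',w')$ be positroid pairs for $\Gr(k,n)$ and $\Gr(k',n')$.
\begin{enumerate}[label=(\roman*)]
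\item The link $L(u,w)$ is a split union of fibered strongly quasipositive links.
\item If $L(u,w)$ and $L(u',w')$ are smoothly isotopic, up to split unknots, then $\Pi_{u,w}\approx\Pi_{u',w'}$.
\item If $L(u,w)$ and $L(u',w')$ are smoothly isotopic knots, then $\Pi_{u,w}/H\cong\Pi_{u',w'}/H'$, where $H$ and $H'$ are the diagonal tori of $\mathrm{PGL}_n$ and $\mathrm{PGL}_{n'}$.
\item If $L(\beta)$ and $L(\beta')$ are smoothly isotopic to the same split union of fibered strongly quasipositive links, then $X(\beta)\approx X(\beta')$.
\end{enumerate}
\end{thm}

The quotient in (iii) is the positroid Catalan variety of \cite{GL2}, whose cohomology is the top $a$-degree part of the Khovanov--Rozansky homology of the knot. Part (iii) says that the variety itself is a knot invariant, and hence so are its homotopy type and its cohomology ring. Part (iv) covers all closures of positive braids.

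Both theorems come from a statement in arbitrary symmetric Kac--Moody type. Let $\Gamma$ be a finite connected graph without loops, possibly with multiple edges, that is not a Dynkin diagram. Every Dynkin diagram is a full subgraph of such a graph, so finite types are included. Let $W$, $\Br(\Gamma)$ and $G$ be its Weyl group, Artin group and Kac--Moody group. We call \emph{Markov equivalence} the equivalence relation on $\Br(\Gamma)$ generated by
\begin{equation}\label{eq:markov}
b\sim gbg^{-1}\quad\text{for all } b,g,\qquad\qquad b\sim\s_jb\quad\text{for } b\in\langle\s_i: i\neq j\rangle .
\end{equation}
For $u\leq w$ in $W$, let $\rich(u,w)=(B_-uB\cap BwB)/B$ be the open Richardson variety. Let $\cC_{u,w}$ be Leclerc's Frobenius category, defined in Section \ref{ssec:category}, and let $\underline{\cC}_{u,w}$ be its stable category.

\begin{thm}\label{thm:markov}
Let $u\leq w$ and $u'\leq w'$ in $W$, and suppose that $\s_u^{-1}\s_w$ and $\s_{u'}^{-1}\s_{w'}$ are Markov equivalent. Then:
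\begin{enumerate}[label=(\roman*)]
\item There is a triangle equivalence $\underline{\cC}_{u,w}\simeq\underline{\cC}_{u',w'}$.
\item $\rich(u,w)\approx\rich(u',w')$.
\end{enumerate}
\end{thm}

No condition is placed on the intermediate braids. Section \ref{sec:divisors} constructs the divisors and proves their invariance, and Section \ref{sec:richardson} deduces Theorem \ref{thm:markov}. We do not prove that our isomorphisms are quasi-cluster isomorphisms; Section \ref{sec:remarks} discusses this point.

\medskip
\noindent{\bf Notational Conventions}: We work over $\C$, and all functors are $\C$-linear. Links are oriented. Modules are left modules unless we say otherwise, and $D$ denotes the vector space dual. An unadorned $\otimes$ is the derived tensor product over the preprojective algebra. We write $\add M$ for the category of summands of finite direct sums of copies of $M$, and $\int(\cdot)\,d\chi$ for the integral of a constructible function with respect to the Euler characteristic.

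\section{Divisors and Markov Moves}\label{sec:divisors}

In this section we define the divisors of a braid. We transport them along the two moves \eqref{eq:markov} in Subsections \ref{ssec:divisors} and \ref{ssec:stab}. In Subsection \ref{ssec:unique} we show that all divisors of a Richardson braid are quasi-isomorphic.

\subsection{Preliminaries on preprojective algebras}

Let $\La$ be the preprojective algebra of $\Gamma$, graded by path length, with vertex idempotents $e_i$. Put $I_i=\La(1-e_i)\La$ and $S_i=\La/I_i$. The latter is one-dimensional, and we regard it as an algebra, a bimodule or a simple module as needed. Let $\nil\La$ be the category of finite-dimensional nilpotent modules. Dimension vectors are viewed in the root lattice.

We use the following facts from \cite{CB,IR,BIRS,AIRT}; see also \cite[Section 5]{BKT}, and \cite{SY} for the uncompleted algebra.

\begin{enumerate}[label=(P\arabic*)]
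\item The modules $\La e_i$ and $e_i\La$ are infinite-dimensional. A finite-dimensional module $M$ is perfect, and $\Ext^k(N,M)\cong D\Ext^{2-k}(M,N)$ naturally for every perfect $N$. In particular $\Ext^k(M,\La)=0$ for $k\neq2$. For $M,N\in\nil\La$,
\[(\dv M,\dv N)=\dim\Hom(M,N)+\dim\Hom(N,M)-\dim\Ext^1(M,N).\]

\item For a reduced word $w=s_{i_1}\cdots s_{i_\ell}$, the ideal $I_w=I_{i_1}\cdots I_{i_\ell}$ depends only on $w$ and has finite codimension. Multiplication gives $I_{i_1}\otimes\cdots\otimes I_{i_\ell}\cong I_w$. On either side, $I_w$ is a tilting module of projective dimension at most one with endomorphism ring $\La$. Thus it is an invertible object in the derived category of graded bimodules.

\item The categories
\[\cT_w=\{M:\Ext^1(I_w,M)=0\}=\{M:\Hom(M,\La/I_w)=0\},\qquad \cF_w=\{M:\Hom(I_w,M)=0\}\]
form a torsion pair in $\nil\La$. They consist of the quotients of sums of copies of $I_w$, and of the submodules of sums of copies of $\La/I_w$, respectively. The category $\cF_w$ is Frobenius, with projective-injective objects $\add(\La/I_w)$. It contains a module $V$ with $\Ext^1(V,V)=0$ such that every $M\in\cF_w$ fits in an exact sequence $0\to M\to V^0\to V^1\to0$ with $V^0,V^1\in\add V$.
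\end{enumerate}

By (P2), the bimodules $I_i$ satisfy the braid relations. Hence every $b\in\Br(\Gamma)$ determines, up to isomorphism, an invertible complex of graded bimodules $I_b$, with $I_{bb'}\cong I_b\otimes I_{b'}$ and $I_{\s_w}=I_w$. The subword property gives $I_w\subseteq I_u$ for $u\leq w$.

The grading enters through the following observation.

\begin{lemma}\label{lem:rigid}
Every homomorphism $I_we_i\to\La e_i$ of degree zero is a scalar multiple of the inclusion. The same holds for the right modules $e_iI_w$ and $e_i\La$.
\end{lemma}

\begin{proof}
The module $\La e_i/I_we_i$ is finite-dimensional. By (P1), the homomorphism extends uniquely to an endomorphism of $\La e_i$. This endomorphism has degree zero, so it is a scalar.
\end{proof}

\subsection{The divisors of a braid}\label{ssec:divisors}

A \emph{graded dg-algebra} is a dg-algebra with a second, internal grading that is preserved by the differential. We allow the zero algebra.

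\begin{definition}
A \emph{divisor} of $b\in\Br(\Gamma)$ is a homomorphism of graded dg-algebras $\La\to R$ such that $H^*(R)$ is finite-dimensional, and the homotopy fiber of $\La\to R$ is isomorphic to $I_b$ in the derived category of graded $\La$-bimodules.
\end{definition}

One may think of $\La$ as a surface, of $I_b$ as a line bundle, and of $R$ as the zero scheme of a section $I_b\to\La$. Forgetting the internal grading, let $\cD(R)$ be the derived category of dg-modules. Let $\Dfd(R)$ consist of the modules with finite-dimensional total cohomology, and let $\per R\subseteq\Dfd(R)$ be the thick subcategory generated by $R$. The \emph{singularity category} is
\[\Dsg(R):=\Dfd(R)/\per R.\]
It depends only on $\cD(R)$. Indeed, $\per R$ consists of the compact objects, and $M$ lies in $\Dfd(R)$ if and only if $\bigoplus_k\Hom(C,M[k])$ is finite-dimensional for every compact $C$.

\begin{lemma}\label{lem:conj}
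If $R$ is a divisor of $b$, then $gbg^{-1}$ has a divisor $R^g$ with $\Dsg(R^g)\simeq\Dsg(R)$.
\end{lemma}

\begin{proof}
Let $Q$ be a semi-free complex of graded bimodules representing $I_{g^{-1}}$. It is a compact generator of $\cD(\La)$, so $R\otimes_\La Q$ is a compact generator of $\cD(R)$. Let $R^g$ be the opposite of its graded endomorphism dg-algebra. By compactness, $R^g$ also computes the ungraded derived endomorphisms, so $\cD(R^g)\simeq\cD(R)$.

Right multiplication on $Q$ defines a homomorphism $\La\to R^g$. As a map of bimodules it is
\[\La\cong\RHom_\La(Q,Q)\longrightarrow\RHom_\La(Q,R\otimes Q).\]
This map is obtained from $\La\to R$ by applying $I_g\otimes(-)\otimes I_{g^{-1}}$, so its fiber is $I_{gbg^{-1}}$. Since $I_{g^{\pm1}}$ is perfect on both sides, $H^*(R^g)$ is finite-dimensional.
\end{proof}

Divisors can be added, by a pullback construction of the kind used in \cite{LT}. Let $R_1$ and $R_2$ be divisors of $b_1$ and $b_2$. Replace $R_2$ by a quasi-isomorphic semi-free extension of $\La$, so that the ordinary tensor product $R_1\otimes_\La R_2$ computes the derived one. Define
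\[R_1*R_2:=\begin{pmatrix}R_1&(R_1\otimes_\La R_2)[-1]\\0&R_2\end{pmatrix},\qquad\text{with differential }d+[m,-],\quad m=\begin{pmatrix}0&1\otimes1\\0&0\end{pmatrix}.\]
The element $m$ is closed, has cohomological degree one and squares to zero, so this is a graded dg-algebra. The diagonal image of $\La$ commutes with $m$, so $\La\to R_1*R_2$ is a homomorphism of dg-algebras.

\begin{lemma}\label{lem:sum}
The algebra $R_1*R_2$ is a divisor of $b_1b_2$. Consequently every quasipositive braid, meaning every product of conjugates of the generators $\s_i$, has a divisor.
\end{lemma}

\begin{proof}
As a bimodule, $R_1*R_2$ is the homotopy pullback of $R_1\to R_1\otimes R_2\leftarrow R_2$. The fiber of $\La\to R_1*R_2$ is therefore the total fiber of the tensor product of the arrows $\La\to R_1$ and $\La\to R_2$. This is $I_{b_1}\otimes I_{b_2}$. The cohomology is finite-dimensional because $R_2$ is perfect over $\La$.

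The zero algebra is a divisor of the trivial braid, and $S_i$ is a divisor of $\s_i$. The second claim now follows from the first and Lemma \ref{lem:conj}.
\end{proof}

\subsection{Stabilization and destabilization}\label{ssec:stab}

We need a dg version of the fact that one-point extensions preserve singularity categories; compare \cite{Chen}.

\begin{lemma}\label{lem:corner}
Let $R$ be a dg-algebra with finite-dimensional cohomology, let $e$ be a closed idempotent, and put $f=1-e$. If $Re$ is acyclic, or if $H^*(Re)$ is one-dimensional and spanned by $e$, then $\Dsg(R)\simeq\Dsg(fRf)$.
\end{lemma}

\begin{proof}
If $Re$ is acyclic, then $Rf$ is a compact generator and $\cD(R)\simeq\cD(fRf)$.

In the second case, consider the functor $q\colon\cD(R)\to\cD(fRf)$ given by $M\mapsto fM$. Since $fRe$ is acyclic, $fR$ is quasi-isomorphic to $fRf$ as an $fRf$-module. Hence $q$ preserves perfect objects. For the same reason, its fully faithful right adjoint $\RHom_{fRf}(fR,-)$ preserves $\Dfd$. Thus $q\colon\Dfd(R)\to\Dfd(fRf)$ is a Verdier localization.

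It remains to show that $M\in\Dfd(R)$ is perfect whenever $fM$ is. If $fM$ is acyclic, then multiplication $Re\otimes_\C eM\to M$ is a quasi-isomorphism, as one checks after multiplying on the left by $e$ and by $f$. So $M$ is perfect in this case. In general, the map $Rf\otimes^{\mathbf L}_{fRf}fM\to M$ has perfect source, and its cone lies in $\Dfd(R)$ and is killed by $q$. So $M$ is again perfect.
\end{proof}

The next proposition is the main step.

\begin{prop}\label{prop:stab}
Let $b\in\langle\s_i:i\neq j\rangle$.
\begin{enumerate}[label=(\alph*)]
\item For every divisor $R$ of $b$, there is a divisor $R'$ of $\s_jb$ with $\Dsg(R')\simeq\Dsg(R)$.
\item For every divisor $R'$ of $\s_jb$, there is a divisor $R$ of $b$ with $\Dsg(R)\simeq\Dsg(R')$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $e=e_j$ and $f=1-e$. For $i\neq j$ we have $I_ie=\La e$ and $eI_i=e\La$. Therefore
\begin{equation}\label{eq:fixed}
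I_{b^{\pm1}}\,e\cong\La e,\qquad e\,I_{b^{\pm1}}\cong e\La .
\end{equation}
Let $R'$ be any divisor of $\s_jb$. By \eqref{eq:fixed}, $R'e$ is the cone of a map $I_je\to\La e$ of degree zero. This map is nonzero, because its cone has finite-dimensional cohomology. By Lemma \ref{lem:rigid}, $R'e$ is quasi-isomorphic to $S_j$, with cohomology spanned by $e$. Lemma \ref{lem:corner} gives
\begin{equation}\label{eq:corner}
\Dsg(R')\simeq\Dsg(fR'f).
\end{equation}

For Part (a), the same argument shows that $Re$ is the cone of a nonzero scalar on $\La e$. So $Re$ is acyclic and $\Dsg(R)\simeq\Dsg(fRf)$. We may assume that $R$ is semi-free over $\La$. Put $R'=S_j*R$. Since $fS_j=0$, we have $fR'f=fRf$, and \eqref{eq:corner} finishes the proof.

For Part (b), let $R$ be the Drinfeld quotient of $R'$ by $e$, see \cite{Dr}. It is obtained by freely adjoining an element $h=ehe$, of cohomological degree $-1$ and internal degree $0$, with $dh=e$. The fiber of $R'\to R$ is the bar complex computing $R'e\otimes^{\mathbf L}_{eR'e}eR'$. Since $\C\to eR'e$ is a quasi-isomorphism, we obtain a triangle of graded $\La$-bimodules
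\[S_j\otimes_\C Y\longrightarrow R'\longrightarrow R\longrightarrow,\qquad\text{where } Y=eR'.\]
It follows that $H^*(R)$ is finite-dimensional and that $fR'f\to fRf$ is a quasi-isomorphism. Moreover $Re$ and $eR$ are acyclic, because $e=dh$. By Lemma \ref{lem:corner} and \eqref{eq:corner}, $\Dsg(R)\simeq\Dsg(R')$.

We must show that the fiber $J$ of $\La\to R$ is isomorphic to $I_b$. The octahedral axiom gives a triangle $I_j\otimes I_b\to J\to S_j\otimes_\C Y\to$. Put $J'=J\otimes I_{b^{-1}}$ and $Y'=Y\otimes I_{b^{-1}}$. Then we have a triangle
\begin{equation}\label{eq:J}
I_j\longrightarrow J'\longrightarrow S_j\otimes_\C Y'\xrightarrow{\ \delta\ }I_j[1].
\end{equation}
Since $eR$ is acyclic, $eJ\cong e\La$, and so $eJ'\cong e\La$ by \eqref{eq:fixed}. Multiplying \eqref{eq:J} on the left by $e$ gives a triangle $eI_j\to e\La\to Y'\to$ of graded right modules. The cohomology of $Y'$ is finite-dimensional, so Lemma \ref{lem:rigid} shows that the first map is a nonzero multiple of the inclusion. Hence $Y'$ is the simple right module $S_j$, and $\delta\neq0$ because the inclusion does not split.

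Thus $\delta$ is a nonzero class in $\Ext^1(S_j,I_j)$, computed in graded bimodules. By (P1), the complex of derived bimodule homomorphisms from $S_j$ to $\La$, which is
\[\RHom_{\La^\op}\bigl(S_j,\RHom_\La(S_j,\La)\bigr),\]
has no cohomology in degrees below two. So $\Ext^1(S_j,I_j)$ is spanned by the class of $0\to I_j\to\La\to S_j\to0$. We conclude that $J'\cong\La$, and hence $J\cong I_b$.
\end{proof}

\subsection{Divisors of Richardson braids}\label{ssec:unique}

For $u\leq w$, put $P_{u,w}:=I_u/I_w$.

\begin{prop}\label{prop:unique}
The braid $\s_u^{-1}\s_w$ has a divisor, and each of its divisors is quasi-isomorphic to the ordinary algebra $\End_\La(P_{u,w})^\op$.
\end{prop}

\begin{proof}
A reduced word for $w$ is obtained from one for $u$ by inserting letters, and each insertion multiplies the braid by a conjugate of a generator. So $\s_u^{-1}\s_w$ is quasipositive, and it has a divisor by Lemma \ref{lem:sum}.

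Let $R$ be any divisor and write $P=P_{u,w}$. Applying $I_u\otimes(-)$ to its defining triangle gives a triangle $I_w\to I_u\to I_u\otimes R\to$. The last term has finite-dimensional cohomology. By Lemma \ref{lem:rigid}, the first map is a nonzero multiple of the inclusion on each $I_we_i$. Hence $I_u\otimes R\cong P$, and the second map is the projection $p\colon I_u\to P$. In particular $H^0(R)$ acts on $P$ from the right, which gives an algebra homomorphism $\alpha\colon H^0(R)\to\End_\La(P)^\op$.

Since $I_u$ is invertible, the adjunction map $R\to\RHom_\La(I_u,I_u\otimes R)$ is a quasi-isomorphism. Its target is concentrated in degree zero, because $P\in\cT_u$. Thus $R$ is quasi-isomorphic to $H^0(R)$, and $r\mapsto\alpha(r)\circ p$ is a bijection $H^0(R)\to\Hom_\La(I_u,P)$. Composition with the surjection $p$ is injective on $\End_\La(P)$, so $\alpha$ is bijective.
\end{proof}

\begin{cor}\label{cor:sing}
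If $u\leq w$, $u'\leq w'$ and the braids $\s_u^{-1}\s_w$ and $\s_{u'}^{-1}\s_{w'}$ are Markov equivalent, then
\[\Dsg\bigl(\End_\La(P_{u,w})^\op\bigr)\simeq\Dsg\bigl(\End_\La(P_{u',w'})^\op\bigr).\]
\end{cor}

\begin{proof}
Choose a divisor of the first braid. Transport it along the sequence of moves using Lemma \ref{lem:conj} and Proposition \ref{prop:stab}, and apply Proposition \ref{prop:unique} at both ends.
\end{proof}

\begin{example}
Let $\Gamma$ contain a full subgraph of type $A_3$, and take $u=1$ and $w=s_2s_1s_3s_2$. This is the top positroid in $\Gr(2,4)$. Removing $\s_1$ and $\s_3$ gives the braid $\s_2^2$. Its divisor $S_2*S_2$ is quasi-isomorphic to $\C[t]/(t^2)$, with $t$ in cohomological degree $-1$. The singularity category consists of $2$-periodic complexes of vector spaces with finite-dimensional cohomology in each degree. This is the cluster category of type $A_1$.
\end{example}

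\section{Richardson Varieties and their Categories}\label{sec:richardson}

In this section we prove Theorem \ref{thm:markov}. Subsections \ref{ssec:category} and \ref{ssec:ring} follow Leclerc \cite{Lec} and Kalck \cite{Kal}, who treat Dynkin type. We include proofs because we need Kac--Moody type. Subsection \ref{ssec:recover} recovers the variety from the stable category. Throughout, we fix $u\leq w$ and write $P=P_{u,w}$.

\subsection{Leclerc's category}\label{ssec:category}

Define $\cC_{u,w}:=\cT_u\cap\cF_w$. It is closed under extensions and summands in $\nil\La$. An object $T$ is \emph{cluster-tilting} if $\add T=\{M\in\cC_{u,w}:\Ext^1(T,M)=0\}$.

\begin{prop}\label{prop:category}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\cC_{u,w}$ is a Frobenius category with projective-injective objects $\add P$.
\item It has a cluster-tilting object.
\item For every cluster-tilting object $T$, the algebra $\End(T)$ has global dimension at most $3$.
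\item There is a triangle equivalence $\underline{\cC}_{u,w}\simeq\Dsg(\End(P)^\op)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\cC=\cC_{u,w}$, and let $tN$ be the torsion submodule of $N$ for the pair $(\cT_u,\cF_u)$. Then $t$ maps $\cF_w$ into $\cC$, and $t(\La/I_w)=P$.

For Part (a), let $M\in\cC$. Since $\Hom(M,\La/I_u)=0$, the group $\Ext^1(M,P)$ embeds in $\Ext^1(M,\La/I_w)=0$. So $P$ is injective, and it is projective by (P1). Choose an embedding of $M$ in some $(\La/I_w)^m$ with cokernel in $\cF_w$. Its image lies in $P^m$, and $P^m/M\in\cC$. So there are enough injectives.

Next let $N\to M$ be a morphism in $\cC$ through which every morphism $P\to M$ factors. We claim that it is surjective with kernel in $\cC$. Every map $I_u\to M$ vanishes on $I_w$, so it factors through $P$ and lifts to $N$. Since $M$ is generated by $I_u$, the map $N\to M$ is surjective. Its kernel $N'$ lies in $\cF_w$. The long exact sequence for $\Hom(I_u,-)$ gives $\Ext^1(I_u,N')=0$, so $N'\in\cT_u$. This proves the claim. Taking $N\in\add P$ shows that there are enough projectives.

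For Part (b), let $V$ be as in (P3) and put $T=tV$. We have $\Hom(T,V/T)=0$, and hence $\Ext^2(V/T,T)=0$ by (P1). So in the sequence
\[\Ext^1(V,T)\longrightarrow\Ext^1(T,T)\longrightarrow\Ext^1(T,V)\]
the first map is surjective and the second is injective. The composite factors through $\Ext^1(V,V)=0$. Therefore $\Ext^1(T,T)=0$.

For $M\in\cC$, take $0\to M\to V^0\to V^1\to0$ as in (P3). Then $M\subseteq tV^0$, and $tV^0/M$ is a torsion submodule of $V^1$ with torsion-free quotient. So $0\to M\to tV^0\to tV^1\to0$ is exact. If $\Ext^1(T,M)=0$, this sequence splits and $M\in\add T$.

For Part (c), let $T$ be any cluster-tilting object, so that $P\in\add T$. Apply the claim in (a) to a right $\add T$-approximation $T^0\to M$ of $M\in\cC$. Its kernel $T^1$ satisfies $\Ext^1(T,T^1)=0$. We get an exact sequence
\begin{equation}\label{eq:approx}
0\to T^1\to T^0\to M\to0,\qquad T^0,T^1\in\add T .
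\end{equation}
Thus $\Hom(T,M)$ has projective dimension at most one. The second syzygy of any finitely generated $\End(T)^\op$-module has the form $\Hom(T,N)$, where $N$ is the kernel of a morphism in $\add T$. This equals $\Hom(T,tN)$, and $tN\in\cC$. Part (c) follows.

Part (d) follows from (a)--(c) and \cite[Theorem 2.7]{KIWY}. That theorem concerns an idempotent complete Frobenius category with projectives $\add P$, containing an object $T$ such that $P\in\add T$ and $\End(T)$ is noetherian of finite global dimension. It states that $\End(P)$ is Iwanaga--Gorenstein and that $\Hom(P,-)$ identifies the category with the Gorenstein projective modules. The stable category is then the singularity category.
\end{proof}

\subsection{The coordinate ring}\label{ssec:ring}

Let $\fn$ be the positive part of the Kac--Moody algebra, with generators $E_i$, enveloping algebra $U$ and pro-unipotent group $N$. The ring $\C[N]$ is the graded dual of $U$. Each $M\in\nil\La$ defines a function $\varphi_M\in\C[N]$ of weight $\dv M$. Its value on $E_{i_1}\cdots E_{i_d}$ is the Euler characteristic of the variety of composition series of $M$ with factors $S_{i_1},\dots,S_{i_d}$, read from the top.

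In the irreducible module of highest weight $\varpi_i$, choose extremal vectors $v_{x\varpi_i}$ for $x\in W$. Let $\Delta^i_{x,y}(g)$ be the coefficient of $v_{x\varpi_i}$ in $g\,v_{y\varpi_i}$. We use the following facts, translated to our conventions by duality where needed.

\begin{enumerate}[label=(G\arabic*)]
\item We have $\varphi_{M\oplus M'}=\varphi_M\varphi_{M'}$, and $\varphi_M(xy)=\int_{M'\subseteq M}\varphi_{M/M'}(x)\,\varphi_{M'}(y)\,d\chi$ for $x,y\in U$ \cite{Lus,GLS1}.

\item Choose a generic module $M$ in each irreducible component of each variety of nilpotent modules. The functions $\varphi_M$ form a basis of $\C[N]$ \cite{Lus}. A module with $\Ext^1(M,M)=0$ has an open orbit, so non-isomorphic modules of this kind give distinct basis elements \cite{GLS1,GLS3}.

\item Write $Y_\xi$ for the middle term of an extension $\xi$. By \cite[Theorem 1]{GLS2},
\[\dim\Ext^1(M',M)\cdot\varphi_M\varphi_{M'}=\int_{\mathbb P\Ext^1(M',M)}\varphi_{Y_\xi}\,d\chi+\int_{\mathbb P\Ext^1(M,M')}\varphi_{Y_\eta}\,d\chi .\]

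\item Up to a nonzero scalar, $\varphi_{\La e_i/I_we_i}=\Delta^i_{1,w}$ \cite[Proposition 9.1]{GLS3}.

\item Suppose that both classes of a torsion pair $(\cT,\cF)$ are open in every variety of nilpotent modules. Then the irreducible components are in bijection with the pairs formed by a component generically in $\cT$ and a component generically in $\cF$, and dimension vectors add under this bijection \cite[Theorem 4.4]{BKT}.
\end{enumerate}

\begin{prop}\label{prop:ring}
There is an algebra isomorphism
\[\C[\rich(u,w)]\cong\operatorname{span}\{\varphi_M:M\in\cC_{u,w}\}\,[\varphi_P^{-1}].\]
\end{prop}

\begin{proof}
Write $\fn=\fn(w)\oplus\fn'(w)$, where the two subalgebras contain the positive roots $\alpha$ with $w^{-1}\alpha<0$ and with $w^{-1}\alpha>0$, respectively. Let $N(w)$ be the group of $\fn(w)$. The coordinate ring of the Schubert cell $X_w=NwB/B$ is the annihilator of $U\fn'(w)$ in $\C[N]$. The functions invariant under left translation by $N(w)$ form the annihilator of $\fn(w)U$.

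We first find bases of these two annihilators. The triangle $\RHom(S_i,M)\to M\to\RHom(I_i,M)\to$ shows that $\RHom(I_i,-)$ acts on dimension vectors by $s_i$. Hence
\[w^{-1}\dv M=\dv\Hom(I_w,M)-\dv\Ext^1(I_w,M).\]
So a module in $\cF_w$ has no submodule whose dimension vector is a root of $\fn'(w)$. Likewise, a module in $\cT_w$ has no quotient whose dimension vector is a root of $\fn(w)$. By (G1), $\varphi_M$ annihilates $U\fn'(w)$ if $M\in\cF_w$, and it annihilates $\fn(w)U$ if $M\in\cT_w$.

Both $\cT_w$ and $\cF_w$ are defined by the vanishing of a Hom space, so they are open conditions. Let $\mathsf t$ and $\mathsf f$ be the generating series of the components generically in $\cT_w$ and in $\cF_w$. By (G2) and the Poincar\'e--Birkhoff--Witt theorem, we have coefficientwise inequalities
\[\mathsf f\leq\operatorname{ch}U(\fn(w)),\qquad \mathsf t\leq\operatorname{ch}U(\fn'(w)).\]
By (G5), $\mathsf t\,\mathsf f=\operatorname{ch}U$, which is the product of the right-hand sides. All these series have constant term one, so both inequalities are equalities. Each annihilator is therefore spanned by the corresponding subset of the basis (G2). Applying this to $\cF_w$ and to $\cT_u$ and intersecting, we get
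\begin{equation}\label{eq:inv}
\C[X_w]^{N(u)}=\operatorname{span}\{\varphi_M:M\in\cC_{u,w}\}.
\end{equation}

Next we identify $\varphi_P$. The module $Q_0=\La e_i/I_ue_i$ has dimension vector $d=\varpi_i-u\varpi_i$, and $(d,d)=2d_i$. Let $Q$ be any nilpotent quotient of $\La e_i$ with dimension vector $d$. The spaces $\Hom(Q,Q_0)$ and $\Hom(Q_0,Q)$ each have dimension at most $d_i$. By (P1), both have dimension exactly $d_i$. So the projection $\La e_i\to Q_0$ factors through $Q$, and $Q=Q_0$.

Choose $x\in U$ of weight $d$ with $x\,v_{u\varpi_i}=v_{\varpi_i}$. By (G1), (G4) and the uniqueness of $Q_0$, we have, up to nonzero scalars,
\[\Delta^i_{u,w}(y)=\Delta^i_{1,w}(xy)=\varphi_{Q_0}(x)\,\varphi_{Pe_i}(y)=\varphi_{Pe_i}(y)\qquad\text{for all }y\in U.\]
Hence $\varphi_P$ is a nonzero multiple of $\prod_i\Delta^i_{u,w}$. Its nonvanishing locus in $X_w$ is $X_w\cap uB_-B/B$.

Finally, the action map $N(u)\times B_-uB/B\to uB_-B/B$ is an isomorphism \cite[Section 7.3]{Kum}. Since $X_w$ is stable under $N(u)$, the nonvanishing locus is equivariantly isomorphic to $N(u)\times\rich(u,w)$. Taking invariants and using \eqref{eq:inv} proves the proposition.
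\end{proof}

\subsection{Recovering the variety from the stable category}\label{ssec:recover}

We have no control over the image of a given cluster-tilting object under the equivalences of Section \ref{sec:divisors}. We therefore need an expansion of $\varphi_M$ that holds for every cluster-tilting object, whether or not it can be reached by mutations.

Let $T=T_1\oplus\dots\oplus T_m$ be a cluster-tilting object with pairwise non-isomorphic indecomposable summands, of which $T_1,\dots,T_r$ are the non-projective ones. Regard $HM=\Hom(T,M)$ and $EM=\Ext^1(T,M)$ as modules over $\End(T)^\op$. Let $K$ be the Grothendieck group of the finite-dimensional modules over this algebra.

By Proposition \ref{prop:category}.(c), $K$ has two bases: the classes of the simple modules, and the classes $[HT_k]$. Let $K^\circ$ be the direct summand spanned by the first $r$ simple modules. It contains the class of every submodule of $EM$. By (G1) and (G2), the functions $\varphi_{T_k}$ are algebraically independent. So we can embed the group algebra $\C[K]$ in the fraction field of $\C[N]$ by setting $x^{[HT_k]}=\varphi_{T_k}$. Define
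\[F_M:=\int_{Z\subseteq EM}x^{-[Z]}\,d\chi\ \in\ \C[K^\circ],\]
where $Z$ ranges over the submodules of $EM$.

The next lemma identifies $\varphi_M$ with the cluster character of \cite{Pal,FK}; see \cite{GLS5} for the case of reachable $T$ and $u=1$. The counting argument in its proof goes back to \cite{CK}.

\begin{lemma}\label{lem:character}
For every $M\in\cC_{u,w}$, we have $\varphi_M=x^{[HM]}F_M$.
\end{lemma}

\begin{proof}
We use induction on $\dim EM$. If $EM=0$, then $M\in\add T$ and the claim is clear. Otherwise, choose $k$ with $d=\dim\Ext^1(T_k,M)>0$, and put $g=[HM]+[HT_k]$. For a submodule $Z\subseteq EM$, let $Z_k\subseteq\Ext^1(T_k,M)$ be its $k$-th component.

A nonzero class $\xi\in\Ext^1(T_k,M)$ gives an exact sequence
\[0\to HM\to HY_\xi\to HT_k\to EM\to EY_\xi\to0.\]
The image of $HT_k$ is the submodule generated by $\xi$. So $\dim EY_\xi<\dim EM$, and by induction
\[\varphi_{Y_\xi}=\int_{\{Z\,:\,\xi\in Z_k\}}x^{g-[Z]}\,d\chi .\]

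Now let $\eta\in\Ext^1(M,T_k)=D\Ext^1(T_k,M)$ be nonzero. Then $[HY_\eta]=g$, and $EY_\eta$ is the kernel of the connecting map $EM\to\Ext^2(T,T_k)=D\Hom(T_k,T)$. By the naturality in (P1), this map sends $\zeta$ to the functional $h\mapsto\pm\eta(h^*\zeta)$. So $EY_\eta$ is the largest submodule $Z\subseteq EM$ with $\eta(Z_k)=0$. It is a proper submodule, and by induction
\[\varphi_{Y_\eta}=\int_{\{Z\,:\,\eta(Z_k)=0\}}x^{g-[Z]}\,d\chi .\]

Substitute both formulas in (G3) and exchange the order of integration. For fixed $Z$, the admissible $\xi$ form a projective space of Euler characteristic $\dim Z_k$. The admissible $\eta$ form one of Euler characteristic $d-\dim Z_k$. Hence $d\,\varphi_M\varphi_{T_k}=d\,x^gF_M$, which is the claim.
\end{proof}

\begin{prop}\label{prop:recover}
If $\underline{\cC}_{u,w}$ and $\underline{\cC}_{u',w'}$ are triangle equivalent, then $\rich(u,w)\approx\rich(u',w')$.
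\end{prop}

\begin{proof}
Let $\pi\colon K\to\overline K$ be the quotient by the classes $[HT_k]$ with $k>r$, and put $\ind M=\pi[HM]$. Inverting $\varphi_P$ amounts to inverting $\varphi_{T_k}$ for all $k>r$. So Proposition \ref{prop:ring} and Lemma \ref{lem:character} give
\begin{equation}\label{eq:span}
\C[\rich(u,w)]\cong\operatorname{span}\{x^gF_M: M\in\cC_{u,w},\ g\in K,\ \pi(g)=\ind M\}\subseteq\C[K].
\end{equation}

We claim that $K^\circ$, $\overline K$, $F_M$, $\ind M$ and $\pi|_{K^\circ}$ depend only on the stable category and on the images of $T$ and $M$ in it. First, $K^\circ$ is the Grothendieck group of the stable endomorphism algebra of $T$, and $EM=\underline{\Hom}(T,M[1])$. This determines $F_M$. Next, $\overline K$ is free on $T_1,\dots,T_r$. By \eqref{eq:approx}, $\ind M=[T^0]-[T^1]$ for a triangle $T^1\to T^0\to M\to$ with $T^0,T^1\in\add T$, and this class does not depend on the triangle \cite{Pal}.

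For $\pi|_{K^\circ}$, note that every finite-dimensional module over the stable endomorphism algebra has the form $EM$: take $M[1]$ to be the cone of a morphism in $\add T$ that presents it. Choose an exact sequence $0\to M\to P'\to M[1]\to0$ with $P'\in\add P$. Applying $H$ gives $\pi[EM]=\ind M+\ind M[1]$. This proves the claim.

Now transport $T$ through the equivalence and add the indecomposable projectives. This gives a cluster-tilting object of $\cC_{u',w'}$. So $\C[\rich(u',w')]$ has a description \eqref{eq:span} with the same five pieces of data, but with another surjection $\pi'\colon K'\to\overline K$ in place of $\pi$.

We compare the two lattices as Lam and Speyer compare choices of frozen variables \cite{LS}. Write $K=K^\circ\oplus A$ and $K'=K^\circ\oplus A'$. Let $\widetilde K=K^\circ\oplus A\oplus A'$, and let $\widetilde\pi\colon\widetilde K\to\overline K$ extend both $\pi$ and $\pi'$. Since $\pi$ is surjective, there is a homomorphism $\lambda\colon A'\to K$ with $\pi\lambda=\pi'|_{A'}$. The automorphism $(g,a')\mapsto(g+\lambda a',a')$ of $\widetilde K=K\oplus A'$ fixes $K^\circ$, and its composite with $\pi\oplus0$ is $\widetilde\pi$. It therefore induces an algebra isomorphism
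\[\operatorname{span}\{x^gF_M: g\in\widetilde K,\ \widetilde\pi(g)=\ind M\}\ \cong\ \C[\rich(u,w)]\otimes_\C\C[A'].\]
By symmetry, the left-hand side is also isomorphic to $\C[\rich(u',w')]\otimes_\C\C[A]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:markov}}

Part (i) follows from Corollary \ref{cor:sing} and Proposition \ref{prop:category}.(d). Part (ii) follows from Part (i) and Proposition \ref{prop:recover}.\hfill$\Box$

\section{Braid Varieties and Transverse Links}\label{sec:braid}

In this section we deduce Theorem \ref{thm:transverse}. The idea is to make a braid word reduced by inserting new letters, each used once. This changes the braid by Markov moves and the variety by torus factors.

\subsection{Letters that occur once}

For a vertex $i$ of $\Gamma$, let $B_i(z)\in G$ be the image of $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ under the $i$-th homomorphism $\mathrm{SL}_2\to G$. For a positive word $\beta=\s_{i_1}\cdots\s_{i_\ell}$ and $u\in W$, put
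\[X(u,\beta):=\{z\in\C^\ell: B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)\in B_-uB\}.\]
The partial products parametrize the sequences of flags that start at $B$ and have relative positions $s_{i_1},\dots,s_{i_\ell}$. So if $\beta$ is a reduced word for $w$, then $X(u,\beta)\cong\rich(u,w)$. If $\beta$ is supported on a full subgraph of type $A_{n-1}$ with longest element $w_0$, then $X(w_0,\beta)\cong X(\beta)$.

\begin{lemma}\label{lem:once}
Suppose that the letter $j$ does not occur in $\beta_1$, in $\beta_2$, or in a reduced word for $u$. Then
\[X(u,\beta_1\s_j\beta_2)\cong X(u,\beta_1\beta_2)\times\C^*,\]
and $\s_u^{-1}\beta_1\s_j\beta_2$ is Markov equivalent to $\s_u^{-1}\beta_1\beta_2$.
\end{lemma}

\begin{proof}
For the second claim, conjugate $\s_j$ to the front, remove it, and conjugate back.

For the first claim, write the product as $g=g_1B_j(z)g_2$. The factors $g_1,g_2$ lie in the group generated by the copies of $\mathrm{SL}_2$ with index $i\neq j$. Hence $\Delta^j_{1,1}(g)=z$. This function does not vanish on $B_-uB$, because $u\varpi_j=\varpi_j$. So $z\neq0$ on $X(u,\beta_1\s_j\beta_2)$.

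For $z\neq0$ we have $B_j(z)=y_j(z^{-1})\,\alpha_j^\vee(z)\,x_j(-z^{-1})$, where $x_j$ and $y_j$ are the root subgroups. These lie in the unipotent radicals of two opposite parabolic subgroups, and both radicals are normalized by $g_1$ and $g_2$. Thus $g\in B_-uB$ if and only if $g_1\alpha_j^\vee(z)g_2\in B_-uB$. Moving $\alpha_j^\vee(z)$ to the right through $g_2$ rescales each coordinate of $g_2$ by a power of $z$. This change of coordinates is the required isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:transverse}}\label{ssec:proof-transverse}

The transverse Markov theorem \cite{OS,Wr} states that transversely isotopic closed braids are related by conjugations, positive stabilizations and positive destabilizations. Adding a split unknot of self-linking number $-1$ corresponds to the inclusion $\Br_m\subset\Br_{m+1}$. Choose a sequence of such moves from $\Delta^{-1}\beta$ to $\Delta'^{-1}\beta'$. Choose $p\geq1$ so that every braid in the sequence has at most $p+1$ strands.

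Let $\Gamma$ consist of a path with vertices $1,\dots,p$, together with vertices $t_1,\dots,t_q$, each joined to every vertex of the path by two edges. Here $q$ is any integer larger than the lengths of $\beta$ and $\beta'$. This graph is connected and is not a Dynkin diagram. The chosen sequence shows that $\Delta^{-1}\beta$ and $\Delta'^{-1}\beta'$ are Markov equivalent in $\Br(\Gamma)$.

Consider the word
\[w=s_{i_1}s_{t_1}s_{i_2}s_{t_2}\cdots s_{i_\ell}s_{t_\ell}.\]
Any two adjacent letters generate an infinite dihedral group. So no braid move or cancellation applies, and the word is reduced by Tits' solution of the word problem. Let $u=w_0\in S_n$. Since $\beta$ has Demazure product $w_0$, we have $u\leq w$.

Applying Lemma \ref{lem:once} to $t_1,\dots,t_\ell$ gives $\rich(u,w)\cong X(\beta)\times(\C^*)^\ell$. It also shows that $\s_u^{-1}\s_w$ is Markov equivalent to $\Delta^{-1}\beta$. Construct $u'\leq w'$ from $\beta'$ in the same way. Theorem \ref{thm:markov} now gives
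\[X(\beta)\approx\rich(u,w)\approx\rich(u',w')\approx X(\beta').\]
This proves the theorem.\hfill$\Box$

\section{Positroid Links and Smooth Isotopies}\label{sec:positroid}

In this section we prove Theorem \ref{thm:smooth}. Subsection \ref{ssec:surface} builds a Seifert surface from a Le diagram, and Subsection \ref{ssec:fiber} shows that its components are fiber surfaces. Subsection \ref{ssec:proof-smooth} then upgrades smooth isotopies to transverse isotopies.

\subsection{The surface of a Le diagram}\label{ssec:surface}

Let $(u,w)$ be a positroid pair, and let $\lambda$ be the Young diagram of $w$, drawn in French notation. Label the box $(r,c)$, in row $r$ and column $c$, by $k+c-r$. Listing the boxes in order of increasing $r+c$ gives a reduced word $s_{i_1}\cdots s_{i_\ell}$ for $w^{-1}$. By \cite[Section 19]{Pos}, see also \cite[Section 2.1]{CGGS}, we can mark some boxes with dots so that the undotted boxes spell a reduced word for $u^{-1}$, and so that
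\begin{equation}\label{eq:Le}
\text{a box of $\lambda$ with a dot to its left in its row and a dot below it in its column is dotted.}
\end{equation}

Reversing a braid word only reverses the orientation of its closure. So we may study the reverse $b$ of $\s_u^{-1}\s_w$, read from left to right. Put
\[\tau_j=(\s_{i_1}\cdots\s_{i_{j-1}})\,\s_{i_j}\,(\s_{i_1}\cdots\s_{i_{j-1}})^{-1}.\]
Multiplying $\s_{i_1}\cdots\s_{i_\ell}$ on the left by $\tau_j^{-1}$ deletes its $j$-th letter. Deleting the dotted letters from last to first shows that $b$ is the product of the $\tau_j$ over the dotted boxes, in decreasing order of $j$.

View braids as motions of points in a plane with coordinates $(x,s)$. Let $\theta$ denote time, and let $\s_i$ be a counterclockwise exchange. Place the point $k+1-r$ at $h_r=(-r,0)$, and the point $k+c$ at $v_c=(c,1)$. The word $\s_{i_1}\cdots\s_{i_\ell}$ is realized by sliding the points $h_r$ to the right along $s=0$ and the points $v_c$ to the left along $s=1$. The box $(r,c)$ records the moment when $h_r$ passes $v_c$. This motion extends to an isotopy that preserves the strip $0\leq s\leq1$. Hence the element $\tau_j$ of the box $(r,c)$ is the positive half twist along the straight segment $[h_r,v_c]$.

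The closure of $b$ therefore bounds a strongly quasipositive Seifert surface $\Sigma$. It has $n$ disks, swept out by the rays going down from the points $h_r$ and up from the points $v_c$. For each dot $(r,c)$, it has a positive band along $[h_r,v_c]$ at time $\theta=-(r+c)$. Segments that occur at the same time are disjoint.

The positive normal to $\Sigma$ is $\partial_x$ on the disks of the $h_r$, and $-\partial_x$ on the disks of the $v_c$. Along a positive band it turns through $+\partial_\theta$. So we may use $\nu=(1-2s)\partial_x+2\partial_\theta$ as a positive normal field. Introduce coordinates $(\rho,\gamma,s)$ on $\R^3$ by
\[x=-(1-s)\rho+s\gamma,\qquad\theta=-(\rho+\gamma).\]
In these coordinates:
\begin{itemize}
\item[-] The trajectory of $h_r$ is the line $\{\rho=r,\ s=0\}$, which runs along row $r$.
\item[-] The trajectory of $v_c$ is the line $\{\gamma=c,\ s=1\}$, which runs along column $c$.
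\item[-] The core of the band at the dot $(r,c)$ is the segment $\{(r,c)\}\times[0,1]$, which we call a \emph{rung}.
\item[-] The normal field is $\nu=-\partial_\rho-\partial_\gamma$.
\end{itemize}

Draw the box $(r,c)$ as the unit square centered at $(\rho,\gamma)=(r,c)$. Let $\mathsf G$ be the graph formed by the rungs, by a segment at height $0$ from the first dot of each row to the end of that row, and by a segment at height $1$ from the first dot of each column to the top of that column. Apart from split disks, which come from rows and columns without dots, $\Sigma$ is a ribbon around $\mathsf G$. Its negative push-off takes $\mathsf G$ to $\mathsf G+(\varepsilon,\varepsilon,0)$. Surfaces of this shape are the bipartite ribbon surfaces of \cite{Baa}.

\subsection{Positroid links are fibered}\label{ssec:fiber}

\begin{prop}\label{prop:fiber}
The surface $\Sigma$ is the split union of its connected components, and each component is a fiber surface.
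\end{prop}

\begin{proof}
Let $\overline{\mathsf G}$ be the vertical projection of $\mathsf G$ to the plane $s=\frac12$. It is the union of the hooks of the dots. By \eqref{eq:Le}, a row segment and a column segment meet in this plane only at a dot. So moving the segments vertically to height $\frac12$ only contracts the rungs, and it identifies regular neighborhoods of $\mathsf G$ and $\overline{\mathsf G}$. The components of a plane graph lie in disjoint balls, so $\Sigma$ is the split union of its components. The dots of one component again satisfy \eqref{eq:Le}. We may therefore assume that $\Sigma$ and $\mathsf G$ are connected.

The group $\pi_1(S^3\setminus\overline{\mathsf G})$ is free, with one generator $a_F$ for each bounded face $F$. Put $a_F=1$ for the unbounded face. A loop is read off by recording $a_F^{\pm1}$ each time it passes up or down through a face $F$. The vertical motion above avoids $\mathsf G+(\varepsilon,\varepsilon,0)$. So the push-off homomorphism
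\[\iota\colon\pi_1(\mathsf G)=\pi_1(\Sigma)\longrightarrow\pi_1(S^3\setminus\Sigma)\]
records $a_{F(d)}^{\pm1}$ each time a loop traverses the rung at a dot $d$. Here $F(d)$ is the face immediately northeast of $d$.

Call $d$ \emph{inner} if $F(d)$ is bounded. Bounded faces lie inside $\lambda$, and the hook of $d$ cuts off the part of $\lambda$ northeast of $d$. So if $d$ is inner, then $F(d)$ lies in that part, and $d$ is the unique point of its closure that minimizes $\rho+\gamma$. Conversely, on the closure of any bounded face $F$, the minimum of $\rho+\gamma$ is attained at a dot $d$ with $F=F(d)$. Thus $d\mapsto F(d)$ is a bijection from inner dots to bounded faces.

Let $\mathsf G_0$ be obtained from $\mathsf G$ by deleting the interiors of the inner rungs. For an inner dot $d$, the boundary of $F(d)$ lifts to a closed walk in $\mathsf G$. This walk uses the rung $d$ exactly once, and its other rungs have larger $r+c$. By descending induction on $r+c$, the two ends of every rung are connected in $\mathsf G_0$. So $\mathsf G_0$ is connected. For each inner dot $d$, there is therefore a based loop that traverses the rung $d$ once and otherwise stays in $\mathsf G_0$. Its image is $a_{F(d)}^{\pm1}$. Hence $\iota$ is surjective.

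Both groups are free of rank equal to the number of bounded faces, so $\iota$ is an isomorphism. The exterior of $\Sigma$ is a handlebody, and one side of $\Sigma$ includes into it by an isomorphism on fundamental groups. By \cite[Theorem 10.2]{Hem}, the exterior is the product of that side with an interval; this is also clear when $\Sigma$ is a disk. Thus $\Sigma$ is a fiber surface.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}\label{ssec:proof-smooth}

Part (i) follows from Proposition \ref{prop:fiber}. For the other parts we use a theorem of Etnyre and Van Horn-Morris \cite[Corollary 1.2 and Theorem 1.6]{EV}. It states that a fibered link in $S^3$ with fiber $F$ has at most one transverse representative with self-linking number $-\chi(F)$, up to transverse isotopy. We need it for split unions.

\begin{lemma}\label{lem:EV}
Let $L$ be a split union of fibered strongly quasipositive links $L_1,\dots,L_c$. Any two quasipositive braids with closure $L$ have transversely isotopic closures.
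\end{lemma}

\begin{proof}
Let $F_i$ be the fiber of $L_i$. By the slice-Bennequin inequality \cite{Rud}, all quasipositive braids with closure $L$ have the same self-linking number. A strongly quasipositive representative shows that this number is $-\sum_i\chi(F_i)$. The self-linking number is additive under split unions, and it is at most $-\chi(F_i)$ on $L_i$ by Bennequin's inequality. So equality holds for every $i$. By \cite{EV}, the transverse type of each $L_i$ is determined.

Choose spheres that separate the links $L_i$, and make them convex in the complement of the link. By tightness, each sphere has a connected dividing set. By Giroux flexibility, we may give each sphere the standard characteristic foliation. By the uniqueness of tight contact structures on balls \cite{El}, the pair $(S^3,L)$ is the contact connected sum of the pairs $(S^3,L_i)$, taken away from the links. This sum is independent of choices \cite[Section 4.12]{Gei}. So the two transverse links are related by a coorientation-preserving contactomorphism of $S^3$. Such a map is contact isotopic to the identity \cite{El}.
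\end{proof}

For Part (iv), the word $\beta$ contains a reduced word for $w_0$, so $\Delta^{-1}\beta$ is quasipositive. The same holds for $\beta'$. Now apply Lemma \ref{lem:EV} and Theorem \ref{thm:transverse}.

For Part (ii), add trivial strands so that the quasipositive braids $\s_u^{-1}\s_w$ and $\s_{u'}^{-1}\s_{w'}$ have isotopic closures. By Part (i) and Lemma \ref{lem:EV}, the closures are transversely isotopic. As in Section \ref{ssec:proof-transverse}, the two braids are then Markov equivalent in $\Br(\Gamma)$, for a graph $\Gamma$ containing a long enough path as a full subgraph. Theorem \ref{thm:markov} gives $\rich(u,w)\approx\rich(u',w')$. Finally, $\Pi_{u,w}\cong\rich(u,w)$ by \cite{KLS}.

For Part (iii), let $f$ be the bounded affine permutation of $(u,w)$. Since $L(u,w)$ is a knot, $f$ is an $n$-cycle modulo $n$. Let $p_1,\dots,p_n$ be the Pl\"ucker coordinates of its Grassmann necklace. The ratio $p_{i+1}/p_i$ is a unit on $\Pi_{u,w}$, and its weight is $\epsilon_{f(i)}-\epsilon_i$, with indices modulo $n$. For $1\leq i<n$, these weights form a basis of the character lattice of $H$. So the ratios define an equivariant map $\Pi_{u,w}\to H$. It follows that $\Pi_{u,w}\cong Y\times H$ with $Y=\Pi_{u,w}/H$; compare \cite{GL2}.

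The $p_i$ are the frozen variables of a cluster structure on the cone over $\Pi_{u,w}$ \cite{GL1}. The units of a cluster algebra are the scalar multiples of Laurent monomials in its frozen variables \cite{GLS4}. Hence every unit on $Y$ is constant. The same holds for $Y'=\Pi_{u',w'}/H'$.

By Part (ii), there is an isomorphism $Y\times(\C^*)^a\cong Y'\times(\C^*)^{a'}$. On either side, two points lie in the same fiber over the torus exactly when every unit takes the same value at both. So the isomorphism takes fibers to fibers, and $Y\cong Y'$.\hfill$\Box$

\section{Concluding Remarks on Cluster Structures and Smooth Invariance}\label{sec:remarks}

We close with two questions that the arguments above leave open.

Braid varieties carry cluster structures \cite{CGGLSS}, and \cite[Section 5]{CGGS} conjectures that Legendrian isotopies induce quasi-cluster isomorphisms. The isomorphism in Proposition \ref{prop:recover} takes each function $\varphi_M$ to a unit times the function of the corresponding object. It also matches the cluster-tilting objects of the two categories. However, we have not shown that it preserves the mutation class of the standard cluster-tilting object. This would follow if any two cluster-tilting objects of $\cC_{u,w}$ were related by mutations.

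\begin{question}
Do positroids with smoothly isotopic links have mutation equivalent quivers? Are their Legendrian links Legendrian isotopic?
\end{question}

Second, our method uses only positive Markov moves. This fits the description of cluster categories as Rabinowitz Fukaya categories \cite{BJK,LU}, which are attached to the contact boundary of a Liouville domain. For the links in Theorem \ref{thm:smooth}, the smooth type determines the relevant transverse type. In general it does not, while the equivariant cohomology groups of a braid variety are always smooth invariants.

\begin{question}
Are there braid varieties whose links are smoothly isotopic, but which are not isomorphic up to tori?
\end{question}

By Theorem \ref{thm:transverse}, the two links in such an example would be distinct transverse links with the same smooth type and the same self-linking number.

\end{document}
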